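\documentclass[a4paper, 12pt]{article}
\usepackage{enumerate, theorem}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[height=22.5cm, width=15cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sc}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Cone}{Cone}

\newcommand{\parag}[1]{\paragraph{\sc{#1.}}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{A converse to the monodromy theorem\\ for compact complex manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
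\maketitle

\section*{Abstract}

We determine the local systems on a punctured compact Riemann surface which are direct summands of the $k$-th cohomology of a degenerating family of compact complex manifolds, with no K\"ahler hypothesis. For every $k \geq 1$ they are exactly those which have a lattice and satisfy the conclusion of the monodromy theorem. We obtain corresponding results for perverse sheaves and for constructible complexes. The case $k=1$ rests on an existence theorem for compact complex manifolds fibered in tori with prescribed monodromy.

\parag{AMS Classification} 32 S 40, 32 S 60, 32 G 20, 32 J 18.

\parag{Key words} Monodromy theorem, Gauss-Manin system, non K\"ahler degeneration, complex torus, vanishing cycles, middle convolution.

\section*{Introduction}

Consider a holomorphic map $f : X \to C$ from a compact complex manifold onto a compact Riemann surface, smooth over the complement $U$ of a finite set $S$. At each point of $S$ we have a degeneration with arbitrary singularities. Barlet proves in [B.12], with no K\"ahler hypothesis, that the Brieskorn modules of such a degeneration are \emph{geometric}, a condition which reflects the regularity, monodromy and positivity theorems. For the underlying local system $V = R^kf_*\Q|_U$, and so for each of its direct summands, two restrictions are classical (see [C.69], [L.73]):
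\begin{itemize}
\item[$(L)$] the monodromy group of $V$ preserves a lattice;
\item[$(M_k)$] for some $e \geq 1$, the local monodromies satisfy $(T_s^e - 1)^{k+1} = 0$ for all $s \in S$.
\end{itemize}
When $f$ is projective much more is true. The local system is semi-simple [D.71], only finitely many summands of a given rank can occur over a given $U$ [D.87], and we have the local invariant cycle theorem [C.77] and the decomposition theorem [BBD.82]. Hopf surfaces already show that such statements may fail in general. We ask which restrictions remain. Our main result (theorem \ref{main}) is that there are no others:

\begin{quote}
\emph{For $k \geq 1$, a local system on $U$ is a direct summand of $R^kf_*\Q|_U$ for some compact complex manifold $f : X \to C$ if and only if it satisfies $(L)$ and $(M_k)$.}
\end{quote}

We also control what happens at the singular points. For $k \geq 2$, theorem \ref{perverse} lists the perverse sheaves which are direct summands of $Rf_*\Q[k+1]$; by the Riemann-Hilbert correspondence these describe the rational summands of the Gauss-Manin systems. Theorem \ref{complexes} says that every constructible complex on $C$ with lattices and quasi-unipotent monodromies is, up to a shift, a direct summand of some $Rf_*\Q$. Over a curve this is a converse to the stability of quasi-unipotence under proper direct images [Ka.81].\\

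The first step is theorem \ref{tori}. If $\Lambda$ is any local system of lattices on $U$ with $(T_s-1)^2 = 0$ for all $s$, then $\Lambda^{\oplus 4}$ is the first homology of a family of complex tori which can be compactified over $C$. The twistor families of tori ([Bl.56], [A.58], [So.75]) give a family over $U$. We perturb it explicitly so that Mumford's construction [Mu.72] applies at every puncture. Fibrations in non polarized tori with particular monodromies are the source of the recent complex structures on $S^6$ (see [E.26] for a proof and for the history) and on $T^2\times S^4$ [GTY.26]. Here the monodromy is arbitrary, and the price is the exponent $4$.\\

The second step lowers the size of the Jordan blocks by one and raises the cohomological degree by one. Its model is Katz's middle convolution on the line, whose effect on Jordan blocks is well known ([Kz.96], [DR.03]). We use a version on curves of higher genus, with the double covering of Atiyah [A.69] and Kodaira [Ko.67] as kernel.\\

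All our results concern direct summands over a base of dimension one. We prescribe a summand of the Gauss-Manin system, and not the Brieskorn lattice inside it.

\tableofcontents

\section{The restrictions on a direct image.}

\subsection{Our situation.}

\parag{The situation $(@)$} We fix a compact connected Riemann surface $C$ and a non empty finite set $S \subset C$. We write $j : U := C \setminus S \to C$ for the inclusion and we assume $\chi(U) < 0$. This can always be achieved by enlarging $S$.

A {\bf family over $(C,S)$} is a holomorphic map $f : X \to C$, submersive over $U$, where $X$ is a compact complex manifold each of whose connected components is mapped onto $C$.

\parag{Notations} Sheaves are sheaves of $\Q$-vector spaces unless otherwise stated. A local system {\bf has a lattice} when it satisfies $(L)$. This property passes to subobjects and quotients. It also passes to extensions: our fundamental groups are finitely generated, so rescaling the lattice of the subobject clears all denominators.

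Let $D(C,S)$ be the derived category of bounded constructible complexes on $C$ whose cohomology is locally constant on $U$. For $K \in D(C,S)$ and $s \in C$, let $\psi_sK$ be the complex of nearby cycles and put
$$\phi_sK := \Cone(K_s \to \psi_sK)[-1].$$
Both carry the monodromy $T$. The cohomology of $K$ is locally constant near $s$ exactly when $\phi_sK = 0$. The complex $K$ is perverse exactly when $K|_U$ is concentrated in degree $-1$ and each $\phi_sK$ in degree $0$.

For a finite dimensional space $H$ with an automorphism $T$, we write $H = H_1 \oplus H_{\neq 1}$, where $T-1$ is nilpotent on $H_1$ and invertible on $H_{\neq 1}$.

\begin{defn}
A complex $K \in D(C,S)$ is {\bf realized} when it is a direct summand of $Rf_*\Q_X$ for some family over $(C,S)$.
\end{defn}

No shift is allowed in this definition.

\begin{defn}
Let $k \geq 0$. A complex $K \in D(C,S)$ has {\bf level $\leq k$} when the local systems $\mathcal{H}^i(K)|_U$ have lattices and there is $e \geq 1$ such that, for all $s \in S$ and all $i$,
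$$ (T-1)^k = 0 \ \text{ on } H^i(\phi_sK)_1, \qquad (T^e-1)^{k+1} = 0 \ \text{ on } H^i(\phi_sK)_{\neq 1}. $$
\end{defn}

\parag{Remarks}
\begin{enumerate}
\item A complex has finite level exactly when the $\mathcal{H}^i(K)|_U$ have lattices and quasi-unipotent local monodromies.
\item We have $\phi_s(j_*V[1]) = \psi_sV/\Ker(T-1)$. So $j_*V[1]$ has level $\leq k$ exactly when $V$ satisfies $(L)$ and $(M_k)$.
\item Let $P$ be perverse with $P|_U = V[1]$. Then $j_*V[1]$ is a subquotient of $P$, so it has level $\leq k$ if $P$ does. If $(\phi_sP)_1 = 0$ for all $s$, then $P$ has no subobject and no quotient supported on $S$, so $P = j_*V[1]$.
\end{enumerate}

\parag{Results used} Besides the resolution of singularities of complex spaces and the usual formalism of constructible sheaves, we use the following four statements.
\begin{itemize}
\item[(R1)] ([D.68]) If an endomorphism of a bounded complex $M$ acts on the sheaves $\mathcal{H}^i(M)$ by pairwise distinct rational scalars, then $M \simeq \oplus_i \mathcal{H}^i(M)[-i]$.
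\item[(R2)] ([BBD.82]) For a morphism $h$ between smooth projective varieties, $Rh_*\Q$ is a direct sum of shifted simple perverse sheaves.
\item[(R3)] ([Ma.01]) Let $K, K'$ be constructible complexes on discs with coordinates $x, w$. The stalk at the origin of $\phi_{x+w}(K \boxtimes K')$ is $\phi_0K \otimes \phi_0K'$, with monodromy $T \otimes T$.
\item[(R4)] ([BBD.82] 3.1.16) Let $\mathcal{A}$ be a full abelian subcategory of the sheaves on $C$, stable under kernels, cokernels and extensions. Assume that for $A, B \in \mathcal{A}$ and $i>0$, each element of $\Ext^i_C(A,B)$ is killed by some monomorphism $B \to B'$ of $\mathcal{A}$. Then every bounded complex with cohomology in $\mathcal{A}$ is isomorphic, in the derived category, to a bounded complex of objects of $\mathcal{A}$.
\end{itemize}

\subsection{The monodromy theorem.}

The next proposition is classical. We recall its proof because we need the sharper bound for the eigenvalue $1$, without a K\"ahler hypothesis.

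\begin{prop}\label{necessary}
For a family $f : X \to C$ and $k \geq 0$, the perverse sheaf ${}^p\mathcal{H}^{k+1}(Rf_*\Q_X)$ has level $\leq k$.
\end{prop}

\parag{proof} On $U$ this is $R^kf_*\Q[1]$, and integral cohomology gives a lattice. Fix $s \in S$. If $\sigma : X' \to X$ is a modification of manifolds, then $\Q_X$ is a direct summand of $R\sigma_*\Q_{X'}$ by Poincar\'e duality. So we may assume that the fiber $X_s$ has normal crossings. Let $e$ be a common multiple of the multiplicities of its components.

The space of vanishing cycles of our perverse sheaf is $\mathbb{H}^k(X_s, \Phi)$, where the stalks of $\mathcal{H}^q(\Phi)$ are the reduced cohomology groups $\tilde H^q$ of the Milnor fibers. For a monomial $z_1^{m_1}\cdots z_l^{m_l}$ the monodromy is induced by $z_1 \mapsto \exp(2i\pi/m_1)z_1$, and it permutes the components of the Milnor fiber transitively. So $T^e = 1$ on each $\mathcal{H}^q(\Phi)$, and $T-1$ is invertible on $\mathcal{H}^0(\Phi)$.

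Now $\mathbb{H}^k(X_s,\Phi)$ has a $T$-stable filtration whose graded pieces are subquotients of $H^{k-q}(X_s, \mathcal{H}^q(\Phi))$ for $0 \leq q \leq k$. Hence $(T^e-1)^{k+1} = 0$. The eigenvalue $1$ appears only in the $k$ pieces with $q \geq 1$, on which $T$ is semi-simple. So $(T-1)^k$ vanishes on its generalized eigenspace. $\hfill \blacksquare$

\section{Degenerating tori with prescribed monodromy.}

In this section $\Lambda$ is a local system of free $\Z$-modules of rank $r$ on $U$, with local monodromies $T_s = 1+N_s$ and $N_s^2 = 0$. We put
$$L := (\Lambda \oplus i\Lambda)^{2} \subset (\Lambda \otimes \C)^2.$$
So $L \simeq \Lambda^{\oplus 4}$ and $L \otimes \R = (\Lambda\otimes\C)^2$. Near $s \in S$ we use a coordinate $t$ on a disc $\Delta$ centered at $s$, and we put $\tau := (\log t)/2i\pi$ and $N := N_s$.

\subsection{The periods.}

\begin{prop}\label{periods}
There are a holomorphic vector bundle $E$ of rank $2r$ on $C$ and a morphism of sheaves of groups $\Pi : L \to \mathcal{O}(E)|_U$ with the following properties.
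\begin{enumerate}[i)]
\item For each $x \in U$, $\Pi$ identifies $L_x$ with a lattice of $E_x$.
\item Near $s \in S$, identify $L$ with its group of multivalued sections on $\Delta^*$. Then
$$\Pi(\lambda) = \tilde\lambda + \tau\, \widetilde{N\lambda},$$
where $\lambda \mapsto \tilde\lambda$ is an $\R$-linear map from $L_{\R}$ to the holomorphic sections of $E$ on $\Delta$.
\item With $L_0 := \Ker N \subset L$ and $W := NL$, the map $(\kappa, w) \mapsto \tilde\kappa(0) + i\,\tilde w(0)$ is an isomorphism $L_{0,\R} \oplus W_{\R} \to E_s$.
\end{enumerate}
\end{prop}

\parag{proof} Let $\mathcal{V}$ be Deligne's extension of $\Lambda \otimes \mathcal{O}_U$ to $C$ (see [D.70]). Near $s$, let $V$ be the space of multivalued sections of $\Lambda\otimes\R$. Then $\mathcal{V}|_\Delta = V_{\C}\otimes\mathcal{O}_\Delta$, and a flat section $v$ has coordinates $(1+\tau N)v$. Let $c$ be the complex conjugation of the fibers of $\mathcal{V}|_U$ with respect to $\Lambda \otimes \R$. In these coordinates
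\begin{equation*}
c(a) = (1+iyN)\,\bar a \qquad \text{with} \quad y := 2\im\tau = -\tfrac{1}{\pi}\log|t| . \tag{1}
\end{equation*}
Write $V = V' \oplus NV' \oplus V''$ with $\Ker N = NV' \oplus V''$. Let $Y = Y_s \in \End(V)$ be zero on $V'\oplus V''$ and equal on $NV'$ to the inverse of $N : V' \to NV'$. Then
$$Y^2 = 0, \qquad YNY = Y.$$

Choose a line bundle $\mathcal{L}$ of large degree on $C$, with two sections $\zeta_0, \zeta_1$ without common zero such that $\zeta_1$ vanishes on $S$. As $H^1(C,\End\mathcal{V}\otimes\mathcal{L}(-S)) = 0$, there is a global section $\Theta$ of $\End\mathcal{V}\otimes\mathcal{L}$ with $\Theta(s) = \zeta_0(s)Y_s$ for all $s \in S$. For $\varepsilon \in [0,1]$ we put
$$E := (\mathcal{V}\otimes\mathcal{L})^2, \qquad H := \zeta_1\,\mathrm{id} + \varepsilon\,\Theta,$$
and we define $\R$-linear maps $\Pi_x : \mathcal{V}_x^2 \to E_x$, for $x \in U$, by
\begin{equation*}
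\Pi_x(a,b) := \big(\zeta_0\,a + H\,c(b),\ \zeta_0\, b - H\,c(a)\big). \tag{2}
\end{equation*}
If $a$ and $b$ are flat, so are $c(a)$ and $c(b)$. Hence $\Pi$ sends local sections of $L$ to holomorphic sections of $E$. Property i) means that each $\Pi_x$ is bijective. We prove this for small $\varepsilon > 0$.

\emph{Near $S$, uniformly in $\varepsilon$.} Trivialize $\mathcal{L}$ by $\zeta_0$. Then $H = \varepsilon Y + O(|t|)$. Here and below the implied constants are independent of $\varepsilon \in [0,1]$. Put $R := Yc$ and $J(a,b) := (Rb, -Ra)$. By (1) and (2),
$$\Pi_t = 1 + \varepsilon J + O\big(|t|(1+y)\big).$$
We compute
$$R^2 = Y(1+iyN)\,Y(1-iyN) = iy\,Y + y^2\,YN, \qquad \text{and so} \qquad R^4 = y^2R^2.$$
Therefore $1+\varepsilon^2R^2$ is invertible for \emph{all} $\varepsilon$ and $y$, with inverse
$$1 - \frac{\varepsilon^2}{1+\varepsilon^2y^2}\,R^2 .$$
The operator $(1+\varepsilon J)(1-\varepsilon J)$ acts on both components by $1+\varepsilon^2R^2$. So $1+\varepsilon J$ is invertible, and its inverse has norm $O\big((1+y)^3\big)$. As $|t|(1+y)^4$ tends to $0$ with $t$, there is $\delta > 0$, independent of $\varepsilon$, such that $\Pi_t$ is bijective for $0 < |t| \leq \delta$.

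\emph{Away from $S$.} Take first $\varepsilon = 0$; this is the twistor family. In a local frame of $\mathcal{L}$, an element $(a,b)$ of the kernel satisfies $\zeta_0a + \zeta_1c(b) = 0$ and $\bar\zeta_0c(b) - \bar\zeta_1a = 0$. This linear system in $(a, c(b))$ has determinant $|\zeta_0|^2+|\zeta_1|^2 \neq 0$, so $a=b=0$. The complement of the discs $\{|t| < \delta\}$ is a compact subset of $U$. Hence $\Pi_x$ remains bijective on it for small $\varepsilon$. We fix such an $\varepsilon > 0$, and i) is proved.

For a flat section $\lambda = (a,b) \in V_{\C}^2$ near $s$, formula (2) gives ii) with
$$\tilde\lambda(t) := \big(a + H(t)\bar b,\ b - H(t)\bar a\big).$$

In iii) both sides have real dimension $4r$, so we only check injectivity. Take $\kappa = (a,b) \in (NV'_{\C}\oplus V''_{\C})^2$ and $w = (a',b') \in (NV'_{\C})^2$ with $\tilde\kappa(0) + i\tilde w(0) = 0$. As $H(0) = \varepsilon Y$, this reads
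$$ (a+ia') + \varepsilon Y(\bar b + i\bar b') = 0, \qquad (b+ib') - \varepsilon Y(\bar a + i\bar a') = 0 .$$
In each equation the first term lies in $\Ker N$ and the second in $V'_{\C}$, so all four terms vanish. We get $a = -ia'$ and $b = -ib'$, and then $Y\bar a' = Y\bar b' = 0$. As $Y$ is injective on $NV'_{\C}$, we conclude that $\kappa = w = 0$. $\hfill \blacksquare$

\parag{Remark} For $\varepsilon = 0$ property iii) fails as soon as $N \neq 0$. This is the reason for the perturbation.

\subsection{The singular fibers.}

The map $\Pi$ extends to $j_*L$, whose stalk at $s$ is $L_0$. Put $G := E/\Pi(j_*L)$. Over $U$ this is a family of compact complex tori. Its fiber at $s$ is the complex Lie group $E_s/\tilde L_0(0)$. The next lemma is Mumford's construction, which we write out because no polarization is available.

\begin{lemma}\label{filling}
After shrinking $\Delta$, there is a normal complex space $\bar X_\Delta$, proper over $\Delta$, such that:
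\begin{enumerate}[i)]
\item $G|_\Delta$ is a dense open subset of the smooth locus of $\bar X_\Delta$, and the two spaces coincide over $\Delta^*$;
\item each linear form on $L_{\Q} = H_1(G_t,\Q)$ which vanishes on $W$ is the restriction of a class in $H^1(\bar X_\Delta,\Q)$.
\end{enumerate}
\end{lemma}

\parag{proof} For small $|t|$, proposition \ref{periods} iii) lets us write each vector of $E_t$ uniquely as $\tilde\kappa(t)+i\tilde w(t)$. So $G^\sharp := E|_\Delta/\tilde L_0$ is a complex manifold, and the component $w$ defines a continuous map $h : G^\sharp \to W_{\R}$, additive on the fibers.

Put $W' := L \cap W_{\Q} \subset L_0$ and $\TT := (W\otimes_{\Z}\C)/W'$. This is an algebraic torus. It acts freely on $G^\sharp$ by translations, through the $\C$-linear extension of $w \mapsto \tilde w$. The quotient $B := G^\sharp/\TT$ is a family of compact complex tori over $\Delta$, and $G^\sharp \to B$ is a principal $\TT$-bundle.

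Tile $W_{\R}$ by the $W$-translates of the cube spanned by a basis of $W$. Place this tiling at height $1$ in $(W'\oplus\Z)_{\R}$, and let $Z$ be the toric variety, locally of finite type, of the fan of cones over its cells. The height gives a function $t : Z \to \C$, and $\{t \neq 0\} = \TT\times\C^*$. Define
$$\mathcal{G} := (G^\sharp \times_\Delta Z|_\Delta)/\TT .$$
It contains $G^\sharp$ as the open set attached to the vertex $0$, and it equals $G^\sharp$ over $\Delta^*$.

For $\lambda \in L$, the translation by $\Pi(\lambda)$ extends to an automorphism of $\mathcal{G}$. Indeed the translation by $\tilde\lambda$ is a $\TT$-equivariant automorphism of $G^\sharp$. The translation by $\tau N\lambda \in \TT$ extends to $Z$, since it corresponds to the shear of the fan which translates the tiling by $N\lambda$. So $L/L_0$ acts on $\mathcal{G}$.

Over $\Delta^*$ put $u := h/\im\tau$, and fix a small $\delta>0$.

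\parag{Claim} A subset of $\mathcal{G}$ lying over $\{0<|t|\leq\delta\}$ is relatively compact in $\mathcal{G}$ if and only if $u$ is bounded on it.

\parag{proof of the claim} The map $B \to \Delta$ is proper. In a trivialization of $G^\sharp \to B$ near a compact set, with fiber coordinate $z \in \TT$, the difference $h - \im z$ is bounded. Also $\im\tau$ is bounded below by a positive constant. So it is enough to treat $Z$ with the function $u_0 := \im z/\im\tau$.

The chart attached to a cube $\sigma$ is embedded in an affine space by finitely many monomials. Their absolute values are $|t|^{\ell(u_0)}$, where the $\ell$ are affine functions such that $\sigma = \cap_\ell\{\ell \geq 0\}$. If $u_0 \in \sigma$, these monomials are bounded by $1$, which gives relative compactness. Conversely, if they are bounded, each $\ell(u_0)$ is bounded below, so $u_0$ is bounded. A bounded subset of $W_{\R}$ meets finitely many cubes, and a compact subset of $Z$ is a finite union of compact subsets of charts. The claim follows. $\hfill \square$

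\parag{end of the proof of \ref{filling}} The translation by $\Pi(\lambda)$ adds to $u$ the vector
$$N\lambda + h(\tilde\lambda(t))/\im\tau .$$
This is a linear function of $\lambda \in (L/L_0)_{\R}$. For small $\delta$ it is uniformly close to the isomorphism $N : (L/L_0)_{\R} \to W_{\R}$. We draw three consequences.

First, the action is properly discontinuous. If a relatively compact open set meets its translate by $\lambda$, it does so at a point where $t \neq 0$, and then the claim bounds $\lambda$. Second, the action is free: for $t \neq 0$ a non zero element changes $u$, and for $t=0$ it fixes no cell of the tiling. Third, each orbit over $\{0<|t|\leq\delta\}$ meets a fixed set on which $u$ is bounded. By the claim and by density, the part of the quotient over $\{|t| \leq \delta\}$ is compact.

So $\bar X_\Delta := \mathcal{G}/(L/L_0)$ is a normal complex space, proper over a smaller disc. The translates of the central fiber of $G^\sharp$ correspond to distinct vertices, so they are disjoint. The image of $G^\sharp$ is therefore $G|_\Delta$, which gives i).

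Replacing $G^\sharp$ by $E|_\Delta/\tilde W'$ in the definition of $\mathcal{G}$, we obtain a Galois covering of $\bar X_\Delta$ with group $L/W'$. Over a smooth fiber it is the covering defined by the projection $L \to L/W'$. This gives ii). $\hfill \blacksquare$

\subsection{The existence theorem.}

\begin{thm}\label{tori}
Let $\Lambda$ be a local system of free $\Z$-modules of rank $r$ on $U$ with $(T_s-1)^2=0$ for all $s \in S$. There are a connected compact complex manifold $X$ of dimension $2r+1$ and a holomorphic map $f : X \to C$ with a section such that:
\begin{enumerate}[i)]
\item over $U$, $f$ is a smooth family of complex tori with first homology $\Lambda^{\oplus 4}$;
\item $j_*\Lambda^*_{\Q}[-1]$ is a direct summand of $Rf_*\Q_X$.
\end{enumerate}
\end{thm}

\parag{proof} Glue the spaces $\bar X_\Delta$ to $G|_U$, and let $X$ be a resolution which is an isomorphism over the smooth locus. Then $G$ is open in $X$, the zero section of $G$ is a section of $f$, and i) holds. For ii) we construct morphisms
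$$ j_*L^*_{\Q}[-1] \overset{\alpha}{\longrightarrow} Rf_*\Q_X \overset{\beta}{\longrightarrow} j_*L^*_{\Q}[-1] $$
which induce isomorphisms on $\mathcal{H}^1$ over $U$. This is enough, because an endomorphism of $j_*L_{\Q}^*$ which is invertible on $U$ is invertible.

The group $\pi_1(f^{-1}(\Delta))$ is a quotient of $\pi_1(f^{-1}(\Delta^*))$, and the loop in the zero section is trivial in it. So $H^1(f^{-1}(\Delta),\Q) \to H^1(X_t,\Q)^T$ is injective. It is onto by lemma \ref{filling} ii). Hence $R^1f_*\Q = j_*L^*_{\Q}$. The section gives a decomposition $Rf_*\Q = \Q_C \oplus M$ with $M$ in degrees $\geq 1$. We take for $\alpha$ the natural map $\mathcal{H}^1(M)[-1] \to M$.

Let $g : G \to C$ be the projection and $n := 2r$. The stalk of $R^{2n-i}g_!\Q$ at $x$ is $H_i(G_x,\Q)$. Multiplication by $2$ is a local isomorphism $G \to G$, so its trace is an endomorphism of $Rg_!\Q$. It acts on $R^{2n-i}g_!\Q$ by $2^i$. By (R1), $Rg_!\Q$ is the direct sum of its shifted cohomology sheaves.

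Moreover $R^{2n-1}g_!\Q = j_*L_{\Q}$. Indeed $H_1(G_s,\Z) = L_0$, and the loop defined by $\tilde\kappa(0)$ extends to the loops defined by $\tilde\kappa(t)$. We obtain a morphism
$$ j_*L_{\Q}[1-2n] \longrightarrow Rg_!\Q \longrightarrow Rf_*\Q_X $$
which is an isomorphism on $\mathcal{H}^{2n-1}$ over $U$. The Verdier duals of $j_*L_{\Q}$ and $Rf_*\Q_X$ are $j_*L^*_{\Q}[2]$ and $Rf_*\Q_X[2n+2]$. So the dual morphism, shifted by $-2n-2$, is the required $\beta$. $\hfill \blacksquare$

\section{Lowering the level.}

\subsection{Use of ramified coverings.}

\begin{lemma}\label{cover}
In the situation $(@)$, for each $e \geq 1$ there is a finite covering $\pi : C' \to C$, unramified over $U$, such that $C'$ is connected of genus $\geq 2$ and all ramification indices over $S$ are divisible by $e$.
\end{lemma}

\parag{proof} If $S$ is a single point then $C$ has positive genus, and we first pass to an unramified double covering. So assume $|S| \geq 2$. A small loop around a puncture is then a primitive element of $H_1(U,\Z)$. The covering with group $H_1(U,\Z/e)$ therefore has all its indices over $S$ equal to $e$. Its Euler characteristic is $\deg\pi\cdot(\chi(U)+|S|/e)$, which is negative once $e$ is replaced by a large multiple. $\hfill \blacksquare$\\

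Put $S' := \pi^{-1}(S)$. Then $(C',S')$ is again in the situation $(@)$, and a family over $(C',S')$ is a family over $(C,S)$. So $\pi_*$ sends realized complexes to realized complexes.

\begin{lemma}\label{unipotent}
Let $K \in D(C,S)$ have level $\leq k$. There are a covering $\pi$ as above and $K' \in D(C',S')$ such that:
\begin{enumerate}[i)]
\item $K$ is a direct summand of $\pi_*K'$;
\item $K' = \pi^*K$ outside $S'$, and $(T-1)^k = 0$ on the whole of $H^i(\phi_{s'}K')$ for all $s' \in S'$ and all $i$;
\item $K'$ is perverse if $K$ is.
\end{enumerate}
\end{lemma}

\parag{proof} Take $e$ as in the definition of the level, and $\pi$ from lemma \ref{cover}. On a punctured disc around $s \in S$ we have $K \simeq \oplus_i V^i[-i]$ for some local systems $V^i$, because $\Ext^{m}$ between local systems vanishes there for $m \geq 2$. Put
$$K_{\neq 1} := \oplus_i\, j_!V^i_{\neq 1}[-i] = \oplus_i\, Rj_*V^i_{\neq 1}[-i].$$
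Adjunction gives maps $K_{\neq 1} \to K|_\Delta \to K_{\neq 1}$ whose composition is the identity. So $K|_\Delta = K_1 \oplus K_{\neq 1}$, and $K_1$ has unipotent monodromy.

For $s'$ above $s$, put $K'_{\neq 1} := \oplus_i\, j_*\pi^*V^i_{\neq 1}[-i]$ near $s'$. There is a distinguished triangle
$$M_{s'} \to \pi^*K_{\neq 1} \to K'_{\neq 1} \to M_{s'}[1]$$
with $M_{s'}$ supported at $s'$. A morphism from a complex supported at a point depends only on a neighbourhood of this point. So the first arrows define a global morphism $v : \oplus_{s'} M_{s'} \to \pi^*K$. Let $K'$ be its cone.

Near $s'$ we have $K' \simeq \pi^*K_1 \oplus K'_{\neq 1}$. If $e'$ is the ramification index, then
$$\phi_{s'}K' \simeq \phi_sK_1 \oplus \bigoplus_i \big(\psi_sV^i_{\neq 1}/\Ker(T^{e'}-1)\big)[-i-1],$$
with monodromy $T^{e'}$. This gives ii) and iii).

Consider the trace $\mathrm{tr} : \pi_*\pi^*K = K \otimes \pi_*\Q \to K$. Near $s$, the morphism $\mathrm{tr}\circ\pi_*v$ factors through $K_{\neq 1}$. This complex is of the form $Rj_*(\cdot)$, so it receives no non zero morphism from a complex supported at $s$. Hence $\mathrm{tr}$ factors through $\pi_*K'$. The composition $K \to \pi_*\pi^*K \to \pi_*K' \to K$ is the multiplication by $\deg\pi$, which gives i). $\hfill \blacksquare$

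\subsection{Use of the Atiyah-Kodaira surface.}

In this paragraph $C$ has genus $\geq 2$, and $D \subset C\times C$ is the diagonal.

\parag{The kernel} Let $\nu : \tilde C \to C$ be the unramified covering with group $H_1(C,\Z/2)$. The map $\nu^*$ is divisible by $2$ on $H^1(C,\Z)$ and on $H^2(C,\Z)$. By the K\"unneth formula, the class of the smooth divisor $\tilde D := (\nu\times\nu)^{-1}(D)$ is divisible by $2$. As $\mathrm{Pic}^0$ is divisible, $\mathcal{O}(\tilde D)$ has a square root. So there is a double covering $\Sigma \to \tilde C\times\tilde C$ branched along $\tilde D$.

Let $\rho : \Sigma \to C\times C$ be the resulting finite map, and let $p_1,p_2$ be the projections of $C \times C$. The map $\rho$ is unramified outside $D$, and over $D$ its local form is $z^2 = y-x$. So both maps $q_i := p_i\circ\rho$ are submersions.

Let $\Sc$ be the anti-invariant part of $\rho_*\Q_\Sigma$ under the involution of the double covering. It is the extension by zero of a local system of rank $m := (\deg\nu)^2$ on $C\times C\setminus D$. This local system has finite monodromy, and its monodromy around $D$ is $-1$. We define
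$$\F(K) := Rp_{2*}(p_1^*K\otimes\Sc)[1], \qquad \F^t(K) := Rp_{1*}(p_2^*K\otimes\Sc)[1].$$

\begin{lemma}\label{local}
Let $K \in D(C,S)$.
\begin{enumerate}[i)]
\item We have $\F(K) \in D(C,S)$, and $\phi_s\F(K) \simeq (\phi_sK)^{\oplus m}$ with monodromy $-T$.
\item If $K$ is perverse, so is $\F(K)$.
\item If the cohomology sheaves of $K$ have lattices on $U$, so do those of $\F(K)$.
\end{enumerate}
The same statements hold for $\F^t$.
\end{lemma}

\parag{proof} Let $s$ be any point of $C$. Use the same local coordinate at $s$ on both factors, and call it $x$ on the first and $y$ on the second. Vanishing cycles commute with the proper direct image $Rp_{2*}$, so we must compute $\phi_y(p_1^*K\otimes\Sc)$ along $C\times\{s\}$.

Outside $(s,s)$ the complex $p_1^*K\otimes\Sc$ is locally a pull-back by $p_1$, so it has no vanishing cycles. Near $(s,s)$ use the coordinates $x$ and $w := y-x$. The complex is then $K\boxtimes(j_!\mathbb{L})^{\oplus m}$, where $\mathbb{L}$ is the rank one local system with monodromy $-1$ on the punctured $w$-disc. We have $\phi_0(j_!\mathbb{L}) = \Q[-1]$ with monodromy $-1$. As $y = x+w$, (R3) gives the formula in i). For $s \in U$ this formula shows that $\F(K)$ has locally constant cohomology near $s$.

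Let $K$ be perverse and $y \in U$. The stalk of $\F(K)[-1]$ at $y$ is the hypercohomology of the perverse sheaf $K\otimes\Sc|_{C\times\{y\}}$. This sheaf is both the $!$-extension and the $*$-extension of its restriction to the affine curve $C\setminus\{y\}$. By Artin's vanishing theorem and its dual, the hypercohomology is concentrated in degree $0$. Together with i), this gives ii).

The conclusion of iii) is stable under shifts and cones. So we may assume that $K$ is a sheaf supported at a point, or that $K = j_!V$ where $V$ has a lattice. Then $K$ and $\Sc$ come from constructible sheaves of $\Z$-modules. Hence $\F(K)$ comes from a constructible complex of $\Z$-modules, which gives the lattices. $\hfill \blacksquare$

\begin{prop}[inversion.]\label{inversion}
Every $K \in D(C,S)$ is a direct summand of $\F^t\F(K)$.
\end{prop}

\parag{proof} By base change and the projection formula,
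$$\F^t\F(K) = Rp_{2*}(p_1^*K\otimes M)[2],$$
where $M$ is the direct image of $\Sc(x,y)\otimes\Sc(x',y)$ under $(x,x',y) \mapsto (x,x')$. It is enough to show that $\Q_D[-2]$ is a direct summand of $M$.

The fiber product of $q_2 : \Sigma \to C$ with itself is smooth and projective, and $M$ is a direct summand of the direct image of its constant sheaf. By (R2), $M$ is a direct sum of shifted simple perverse sheaves.

Write $\Sc_x := \Sc|_{\{x\}\times C}$. The stalk of $\mathcal{H}^2(M)$ at $(x,x')$ is
$$H^2_c\big(C\setminus\{x,x'\},\ \Sc_x\otimes\Sc_{x'}\big),$$
the space of coinvariants of the monodromy. For $x \neq x'$ it vanishes, because a loop around $x$ acts by $-1$. On the diagonal, an invariant positive definite form $\Sc\otimes\Sc \to \Q$ induces a surjection $\mathcal{H}^2(M)|_D \to \Q_D$.

At the general point of $D$, a shifted simple perverse sheaf with support $C\times C$ has cohomology only in the degree where it is generically non zero. As $\mathcal{H}^2(M)$ is generically zero, such summands do not contribute to $\mathcal{H}^2(M)$ there. So, on a dense open subset of $D$, the sheaf $\mathcal{H}^2(M)$ is a direct sum of simple local systems whose intermediate extensions to $D$, placed in degree $2$, are direct summands of $M$. As $\Q_D$ is a quotient, one of these local systems is trivial. $\hfill \blacksquare$

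\begin{lemma}\label{geometry}
If $K$ is realized, then $\F^t(K)[-1]$ is realized.
\end{lemma}

\parag{proof} Let $K$ be a direct summand of $Rf_*\Q_X$. Let $X'$ be the fiber product of $f$ and $q_2$, and let $f' : X' \to C$ be induced by $q_1$. As $q_2$ is a submersion, $X'$ is a compact complex manifold. The map $f'$ is open, so each component is mapped onto $C$. By proper base change,
$$Rf'_*\Q_{X'} = Rp_{1*}(p_2^*Rf_*\Q_X\otimes\rho_*\Q_\Sigma),$$
and $\F^t(K)[-1]$ is a direct summand of this complex.

It remains to see that $f'$ is submersive at a point lying over $(x,y) \in U\times C$. If $x \neq y$, then $\rho$ is a local isomorphism there, and $f'$ is locally the projection $C\times X \to C$. If $x=y$, then $f$ is submersive over $y$. So $X' \to \Sigma$ is submersive at our point, and so is its composition with $q_1$. $\hfill \blacksquare$

\subsection{Complexes without singular points.}

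This paragraph is needed only for theorem \ref{complexes}. We keep the assumption that $C$ has genus $\geq 2$. Let $\mathcal{A}$ be the category of local systems on all of $C$ which have a lattice.

\begin{lemma}\label{effacement}
A bounded complex with cohomology in $\mathcal{A}$ is isomorphic, in the derived category, to a bounded complex of objects of $\mathcal{A}$.
\end{lemma}

\parag{proof} We check the hypothesis of (R4) for $A, B \in \mathcal{A}$. A class in $\Ext^1$ is killed by the extension which it defines, and $\Ext^i = 0$ for $i \geq 3$. By Poincar\'e duality, $\Ext^2(A,B)$ is dual to $\Hom(B,A)$. So we need a monomorphism $B \to B'$ such that no non zero morphism $B \to A$ extends to $B'$.

Choose a simple $M \in \mathcal{A}$ of rank larger than those of $A$ and $B$. For instance take $\Q(e^{2i\pi/p})$, with the action given by a surjection $\pi_1(C) \to \Z/p$ for a large prime $p$. Let
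$$0 \to B \to B' \to M\otimes\Ext^1(M,B) \to 0$$
be the universal extension. A morphism $v : B \to A$ extends to $B'$ only if it induces zero on $\Ext^1(M,B)$.

Suppose that the image $I$ of $v$ is non zero. The map $\Ext^1(M,B) \to \Ext^1(M,I)$ is onto, since $\Ext^2(M,\Ker v) = \Hom(\Ker v, M)^* = 0$. The map $\Ext^1(M,I) \to \Ext^1(M,A)$ is injective, since $\Hom(M,A/I) = 0$. Finally $\Ext^1(M,I) \neq 0$, since $\chi(C)<0$. So $v$ does not extend. $\hfill \blacksquare$

\begin{prop}\label{smooth}
If $K$ is a bounded complex with cohomology in $\mathcal{A}$, then some shift of $K$ is realized.
\end{prop}

\parag{proof} After a shift, $K = (K^0 \to \dots \to K^n)$ with $K^i \in \mathcal{A}$, and we may take $n$ even. Rescaling the lattices, we may assume that the differentials preserve them.

Put $W := \oplus_i K^i$. For $1 \leq l \leq n$, let $d_l \in \End(W)$ be the differential $K^{l-1} \to K^l$, extended by zero on the other summands. All products $d_ld_{l'}$ vanish, so the automorphisms $1+d_l$ commute. Let $A$ be a complex torus with $\pi_1(A) = \Z^n$. Letting the $l$-th generator act by $1+d_l$, we obtain a local system $\mathcal{W}$ on $C\times A$ with a lattice $\mathcal{W}_{\Z}$.

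The direct image of $\mathcal{W}$ on $C$ is the Koszul complex
$$\Big(W\otimes\textstyle\bigwedge(\eta_1,\dots,\eta_n),\ \sum_l d_l\otimes\eta_l\Big).$$
Grade it by $\Z^n = \oplus_l\,\Z\epsilon_l$, giving $K^i$ the degree $\epsilon_1+\dots+\epsilon_i$ and $\eta_l$ the degree $-\epsilon_l$. The differential preserves this grading. The part of degree $0$ is $\oplus_i\, K^i\otimes\eta_1\wedge\dots\wedge\eta_i$, which is isomorphic to $K$. So $K$ is a direct summand of the direct image of $\mathcal{W}$.

Finally let $h : X \to C\times A$ be the flat bundle of complex tori $\Hom(\mathcal{W}_{\Z}, \C/\Z[i])$. This is the classical suspension construction (compare [QW.18]). We have $R^1h_*\Q = \mathcal{W}^{\oplus 2}$. By (R1), applied to the multiplication by $2$, the complex $\mathcal{W}[-1]$ is a direct summand of $Rh_*\Q_X$. So the submersion $X \to C$ realizes $K[-1]$. $\hfill \blacksquare$

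\section{The converse theorems.}

\subsection{Local systems and perverse sheaves.}

Both theorems of this paragraph come from the following proposition.

\begin{prop}\label{induction}
In the situation $(@)$, let $P \in D(C,S)$ be a perverse sheaf of level $\leq k$. Assume either that $k \geq 2$, or that $k=1$ and $P$ is of the form $j_*V[1]$. Then $P[-k-1]$ is realized.
\end{prop}

\parag{proof} We argue by induction on $k$, for all pairs $(C,S)$ at once.

Let $k=1$. Then $V$ satisfies $(L)$ and $(M_1)$. For a covering $\pi$ given by lemma \ref{cover}, the local monodromies of $\pi^*V$ satisfy $(T-1)^2=0$. Apply theorem \ref{tori} to the dual of a lattice of $\pi^*V$. It shows that $j_*\pi^*V[-1]$ is realized over $(C',S')$. Its direct image $j_*(V\otimes\pi_*\Q)[-1]$ has $j_*V[-1] = P[-2]$ as a direct summand.

Let $k \geq 2$. By lemma \ref{unipotent} we may assume that $C$ has genus $\geq 2$ and that $(T-1)^k=0$ on each $\phi_sP$. By lemma \ref{local}, $\F(P)$ is perverse, it has a lattice on $U$, and $(T+1)^k = 0$ on each $\phi_s\F(P)$. The eigenvalue $1$ does not occur in these spaces, and $(T^2-1)^k$ vanishes on them. So $\F(P)$ has level $\leq k-1$, and it is of the form $j_*V'[1]$ by remark 3 of paragraph 1.1.

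By induction, $\F(P)[-k]$ is realized. By lemma \ref{geometry}, so is $\F^t\F(P)[-k-1]$. Proposition \ref{inversion} concludes the proof. $\hfill \blacksquare$\\

We can now prove the main result.

\begin{thm}\label{main}
In the situation $(@)$, let $V$ be a local system of $\Q$-vector spaces on $U$ and let $k \geq 1$. The following conditions are equivalent.
\begin{enumerate}[i)]
\item $V$ has a lattice, and there is $e \geq 1$ with $(T_s^e-1)^{k+1} = 0$ for all $s \in S$.
\item $V$ is a direct summand of $R^kf_*\Q|_U$ for a family $f : X \to C$ over $(C,S)$.
\item The same holds for a family with connected fibers.
\end{enumerate}
\end{thm}

\parag{proof} Condition iii) implies ii). Condition ii) implies i), by proposition \ref{necessary} and remarks 2 and 3 of paragraph 1.1. Condition i) implies ii), by proposition \ref{induction} applied to $j_*V[1]$.

Assume ii), and let $X \to C_1 \to C$ be the Stein factorization. The map $C_1 \to C$ is unramified over $U$. Choose a Galois covering $\hat C \to C$ with group $\Gamma$, unramified over $U$, which dominates all components of $C_1$. Form the fiber product over $\hat C$ of the pull-backs of $X$ by all the $C$-morphisms $\hat C \to C_1$. The group $\Gamma$ acts on it. The quotient is a compact complex space, smooth over $U$, whose fiber at $x \in U$ is the product of the connected components of $X_x$.

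Take the closure of its part over $U$ and resolve the singularities. We get a family with connected fibers. As $k \geq 1$, the K\"unneth formula shows that its $k$-th direct image on $U$ contains $R^kf_*\Q|_U$ as a direct summand. $\hfill \blacksquare$

\parag{Remark} Allowing singular fibers over $U$ gives nothing more, since condition i) is unchanged when $S$ is enlarged. The degree $k=0$ is a true exception, because $R^0f_*\Q$ has finite global monodromy. $\hfill \square$

\begin{thm}\label{perverse}
In the situation $(@)$, let $P \in D(C,S)$ be perverse and let $k \geq 2$. The following conditions are equivalent.
\begin{enumerate}[i)]
\item $P$ has level $\leq k$.
\item $P$ is a direct summand of $Rf_*\Q_X[k+1]$ for a family over $(C,S)$.
\item $P$ is a subquotient of ${}^p\mathcal{H}^{k+1}(Rf_*\Q_X)$ for a family over $(C,S)$.
\end{enumerate}
\end{thm}

\parag{proof} Proposition \ref{induction} shows that i) implies ii), and ii) clearly implies iii). The functors $\phi_s$ are exact on perverse sheaves, so iii) implies i) by proposition \ref{necessary}. $\hfill \blacksquare$

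\subsection{Constructible complexes.}

\begin{thm}\label{complexes}
In the situation $(@)$, a complex $K \in D(C,S)$ is a direct summand of $Rf_*\Q_X[n]$, for some family over $(C,S)$ and some integer $n$, if and only if the local systems $\mathcal{H}^i(K)|_U$ have lattices and quasi-unipotent local monodromies.
\end{thm}

\parag{proof} The condition is necessary by proposition \ref{necessary}. If it holds, then $K$ has level $\leq k$ for some $k$, and we argue by induction on $k$. By lemma \ref{unipotent} we may assume that $C$ has genus $\geq 2$ and that $(T-1)^k=0$ on all the $H^i(\phi_sK)$.

For $k=0$ this means that the vanishing cycles are zero, and proposition \ref{smooth} applies. For $k \geq 1$, lemma \ref{local} shows that $\F(K)$ has level $\leq k-1$. So a shift of $\F(K)$ is realized. By lemma \ref{geometry} and proposition \ref{inversion}, a shift of $K$ is realized. $\hfill \blacksquare$

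\subsection{Consequences.}

The next corollary describes the monodromies of the direct factors of the Picard-Fuchs equations of compact complex manifolds. We write $\bar\Z$ for the ring of all algebraic integers.

\begin{cor}
In the situation $(@)$, let $V$ be a complex local system of rank $n$ on $U$ and let $k \geq 1$. Then $V$ is a direct summand of $R^kf_*\C|_U$ for a family over $(C,S)$ if and only if it satisfies $(M_k)$ and its monodromy group is conjugate to a subgroup of $GL_n(\bar\Z)$.
\end{cor}

\parag{proof} An indecomposable representation over $\bar\Q$ remains indecomposable over $\C$. By the Krull-Schmidt theorem, a direct summand of $R^kf_*\C|_U$ is therefore isomorphic to one defined over a number field $F$. The latter preserves an $\mathcal{O}_F$-lattice, which becomes free over $\bar\Z$. It satisfies $(M_k)$ by theorem \ref{main}.

Conversely, as $\pi_1(U)$ is finitely generated, we may assume that the monodromy lies in $GL_n(\mathcal{O}_F)$ for some number field $F$. The underlying $\Q$-local system satisfies $(L)$ and $(M_k)$, and $V$ is a direct summand of its complexification. We apply theorem \ref{main}. $\hfill \blacksquare$

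\parag{Examples}
\begin{enumerate}
\item On the sphere with four punctures, take the local monodromies $A, A^{-1}, B, B^{-1}$ with
$$A = \begin{pmatrix} 1 & n \\ 0 & 1\end{pmatrix}, \qquad B = \begin{pmatrix} 1 & 0 \\ 1 & 1\end{pmatrix}, \qquad n \geq 1 .$$
These local systems are irreducible, and they are pairwise non isomorphic since $\mathrm{tr}(AB) = n+2$. By [D.87] at most finitely many of them occur in projective families. By theorem \ref{tori}, each of them occurs in the $H^1$ of a family of $4$-dimensional tori whose total space is a compact complex manifold, with four singular fibers.
\item Let $V$ have a lattice and unipotent local monodromies, with largest Jordan block of size $l \geq 2$. Then $V$ occurs as a direct summand in degree $l-1$, and in no smaller degree.
\item For the same $V$, the perverse sheaf $j_!V[1]$ has level $\leq l$. So $j_!V$ is a direct summand of some $R^lf_*\Q$. In this summand no non zero local invariant cycle comes from a singular fiber.
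\end{enumerate}

\parag{Questions} For $k=1$ we have proved the conclusion of theorem \ref{perverse} only for the sheaves $j_*V[1]$. Does it hold for all perverse sheaves of level $\leq 1$? Does theorem \ref{complexes} hold over a projective manifold of any dimension?

\section{Bibliography}

\begin{itemize}

\item{[A.58]} Atiyah, M. F. {\it Some examples of complex manifolds}, Bonner Math. Schriften 6 (1958).

\item{[A.69]} Atiyah, M. F. {\it The signature of fibre-bundles}, in Global Analysis (Papers in honor of K. Kodaira), Univ. Tokyo Press (1969), p. 73-84.

\item{[B.12]} Barlet, D. {\it A finiteness theorem for $S$-relative formal Brieskorn modules}, arXiv preprint (2012), version 2 (2014).

\item{[BBD.82]} Beilinson, A., Bernstein, J. and Deligne, P. {\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\item{[C.69]} Clemens, C. H. {\it Picard-Lefschetz theorem for families of nonsingular algebraic varieties acquiring ordinary singularities}, Trans. Amer. Math. Soc. 136 (1969), p. 93-108.

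\item{[C.77]} Clemens, C. H. {\it Degeneration of K\"ahler manifolds}, Duke Math. J. 44 (1977), p. 215-290.

\item{[D.68]} Deligne, P. {\it Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IHES 35 (1968), p. 107-126.

\item{[D.70]} Deligne, P. {\it Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer (1970).

\item{[D.71]} Deligne, P. {\it Th\'eorie de Hodge II}, Publ. Math. IHES 40 (1971), p. 5-57.

\item{[D.87]} Deligne, P. {\it Un th\'eor\`eme de finitude pour la monodromie}, in Discrete Groups in Geometry and Analysis, Progr. Math. 67, Birkh\"auser (1987), p. 1-19.

\item{[DR.03]} Dettweiler, M. and Reiter, S. {\it On the middle convolution}, arXiv:math/0305311.

\item{[E.26]} Engel, P. {\it Complex structures on $S^6$}, arXiv:2609.38442.

\item{[GTY.26]} Gao, M., Tang, Z. and Yan, W. {\it A complex structure on $T^2\times S^4$: the genus-one case of Calabi's problem}, arXiv:2610.06067.

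\item{[Ka.81]} Kashiwara, M. {\it Quasi-unipotent constructible sheaves}, J. Fac. Sci. Univ. Tokyo Sect. IA 28 (1981), p. 757-773.

\item{[Ko.67]} Kodaira, K. {\it A certain type of irregular algebraic surfaces}, J. Analyse Math. 19 (1967), p. 207-215.

\item{[Kz.96]} Katz, N. {\it Rigid Local Systems}, Ann. of Math. Studies 139, Princeton (1996).

\item{[L.73]} Landman, A. {\it On the Picard-Lefschetz transformation for algebraic manifolds acquiring general singularities}, Trans. Amer. Math. Soc. 181 (1973), p. 89-126.

\item{[Ma.01]} Massey, D. {\it The Sebastiani-Thom isomorphism in the derived category}, Compositio Math. 125 (2001), p. 353-362.

\item{[Mu.72]} Mumford, D. {\it An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972), p. 239-272.

\item{[QW.18]} Qin, L. and Wang, B. {\it A family of compact complex and symplectic Calabi-Yau manifolds that are non-K\"ahler}, Geom. Topol. 22 (2018), p. 2115-2144.

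\item{[So.75]} Sommese, A. J. {\it Quaternionic manifolds}, Math. Ann. 212 (1975), p. 191-214.

\end{itemize}

\end{document}
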